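\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={5.8in,8.6in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{A Quadratic Bound on Heegaard Genus in Terms of Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume, such as the complement of a hyperbolic link. We convert an arbitrary generating set of $\pi_1(M)$, with no restriction on the relations, into a Heegaard splitting of controlled genus. We prove that if $\pi_1(M)$ has rank $r$, then the Heegaard genus of $M$ is at most $cr^2$ for a universal constant $c$. For closed non-Haken manifolds the bound is linear.
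\end{abstract}

\maketitle

\section{Introduction}

We bound the Heegaard genus of a hyperbolic $3$-manifold by a quadratic function of the rank of its fundamental group. The problem is a companion to the Meridional Rank Conjecture of Cappell and Shaneson, which predicts that a link whose group is generated by $n$ meridians has a position with $n$ bridges. In both problems one is handed generators and must produce an embedded surface. Blair, Kjuchukova, Velazquez and Villanueva~\cite{BKVV} produce the bridge sphere when generation can be verified by Wirtinger relations in a diagram. Blair, Kjuchukova and Pfaff~\cite{BKP} do so when it can be verified by a larger class of relations, carried by embedded spheres. Here we make no assumption on the generators or on the relations, and we pay for this in the size of the surface.

Write $r(M)$ for the rank of $\pi_1(M)$ and $g(M)$ for the Heegaard genus of $M$, so that $r(M)\le g(M)$. Equality fails for some Seifert fibered spaces~\cite{BZ}. The difference can be arbitrarily large for graph manifolds~\cite{SW} and, by work of Li~\cite{Li}, for hyperbolic manifolds. It is conjectured that the genus of a hyperbolic manifold is nevertheless bounded by some function of its rank; see~\cite[Section 9]{Souto}. Biringer and Souto~\cite{BS} prove a bound which depends also on the injectivity radius, and Zevenbergen~\cite{Zev} treats closed arithmetic manifolds. Our main result is a polynomial bound, with no geometric or arithmetic hypothesis.

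\begin{theorem}\label{thm:main}
There is a constant $c$ such that every orientable hyperbolic $3$-manifold $M$ of finite volume satisfies
\[
g(M)\le c\,r(M)^2 .
\]
\end{theorem}

The proof resembles a coloring sequence in the sense of~\cite{BKVV,BKP}. The generators are the seeds, and the colored region is a submanifold $W\subset M$ with incompressible boundary. At each stage we enlarge the space in which the seeds may move until a new relation first appears. Just before that moment, an immersed surface of area $O(r)$ divides the newly covered territory into pieces which have almost no topology. Therefore the stage costs $O(r)$ handles, however large its volume. A tower argument keeps $|\chi(W)|$ below $r$, so the cost does not compound. Finally, each stage uses up a seed.

Several tools are borrowed. The tower is that of Papakyriakopoulos and Shapiro--Whitehead~\cite{Papa,ShW}, and seeds are counted as in Scott's proof of coherence~\cite{Scott}. Our area estimate for convex cores follows an argument of Kleiner~\cite{Kleiner}; versions of it appear in~\cite{Agol,BS}. The barriers are the $\mu$-bubbles of Gromov~\cite{Gromov}, and the change of metric near their boundary is in the spirit of~\cite{Sha}.

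Section~\ref{sec:prelim} sets up terminology and states the results we quote. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:cons} we obtain a linear bound for manifolds with few incompressible surfaces and record the consequences for links.

\section{Preliminaries}\label{sec:prelim}

All $3$-manifolds are orientable. We call a connected $3$-manifold \emph{aspherical} if it is irreducible and has infinite fundamental group. A \emph{submanifold} of $N$ is a compact codimension-zero submanifold of $\inte N$, possibly empty or disconnected. For a submanifold $P$, we write $N-P$ for the complement of its interior. The constants implicit in the notation $O(\cdot)$ are universal.

\begin{definition}
For a compact $3$-manifold $N$, let $g(N)$ be the least number of $1$-handles in a handle decomposition with one $0$-handle in each component.
\end{definition}

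For a closed manifold this is the Heegaard genus. For a link exterior it is one more than the tunnel number. The genus of a cusped hyperbolic manifold means that of its compact core. We use three standard facts, of which the second follows from the lemmas of Haken and Casson--Gordon~\cite{CG}.
\begin{enumerate}
\item[(G1)] The total genus of $\partial N$ is at most $g(N)$. Attaching $2$- or $3$-handles, or discarding components, does not increase $g$.
\item[(G2)] Attaching a $1$-handle increases $g$ by exactly one if both feet lie on the same component of $N$, and preserves $g$ otherwise.
\item[(G3)] If $N$ and $N'$ are glued along $k$ boundary components, then $g(N\cup N')\le g(N)+g(N')+k$.
\end{enumerate}

A submanifold $W$ of an aspherical manifold $N$ is \emph{essential} if every component of $\partial W$ has positive genus and is $\pi_1$-injective in $N$. Each component of $W$ is then aspherical and $\pi_1$-injective, and its group is one-ended.

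\begin{theorem}[Schultens~\cite{Schultens}]\label{thm:cut}
Let $Z$ be an essential submanifold of a closed hyperbolic $3$-manifold. Let $Z'$ be obtained by cutting $Z$ along a closed two-sided incompressible surface $S$ with no spherical components. Then $g(Z')=O(g(Z)+|\chi(S)|)$.
\end{theorem}

The inequality in~\cite{Schultens} has a further term, linear in the maximal number of disjoint non-parallel essential annuli in $Z'$. Since $Z'$ contains no incompressible torus, that number is $O(|\chi(\partial Z')|)$, and it is absorbed by (G1).

\begin{definition}
Let $P$ be a submanifold of an aspherical manifold $N$. If $\partial P$ contains a sphere, add the ball it bounds to $P$ or remove that ball from $P$, whichever eliminates the sphere. Otherwise, if $\partial P$ has a compressing disk $D$ with $D\cap\partial P=\partial D$, add a neighborhood of $D$ to $P$ or remove one from $P$. Repeating these moves yields an essential submanifold, called a \emph{reduction} of $P$.
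\end{definition}

If an essential submanifold $W$ is disjoint from $\partial P$, the disks can be chosen to miss $W$, and then the balls miss $W$ too. We say that such a reduction \emph{avoids} $W$.

An \emph{expansion} of $P$ is a connected complex obtained from $P$ by adding finitely many vertices and edges. A map from an expansion of $P$ to the ambient manifold is always understood to extend the inclusion of $P$. When we say that one map \emph{factors through} another, we mean up to a homotopy which fixes the submanifold denoted $W$.

\begin{definition}
Let $M$ be a closed hyperbolic $3$-manifold of rank $r$. A \emph{partial coloring} of $M$ is a triple $(W,V,f)$, where $W\subset M$ is essential, $V$ is an expansion of $W$ with $\chi(V)\ge 1-r$, and $f\colon V\to M$ is $\pi_1$-surjective.
\end{definition}

For a finitely generated group $H$, let $\sigma(H)$ be the number of factors in its Grushko decomposition, cyclic factors included. Put $\sigma(V)=\sigma(\pi_1V)$; we think of this as the number of remaining seeds. The non-cyclic factors of $\pi_1V$ are the groups of the components of $W$, so
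\begin{equation}\label{eq:chi}
\chi(V)=\chi(W)+1-\sigma(V).
\end{equation}
In particular, $|\chi(\partial W)|\le 2r-2$ for every partial coloring.

We denote by $\Per(E)$ the perimeter of a measurable set $E\subset M$; see~\cite{Maggi}. It is at most the area of the topological boundary of $E$, and
\[
\Per(E\cup F)+\Per(E\cap F)\le \Per(E)+\Per(F).
\]
Mean curvature is the sum of the principal curvatures, and is positive on the boundary of a ball.

Lastly, fix $\varepsilon>0$ such that $2\varepsilon$ is less than the Margulis constant. The \emph{thick part} of $M$ consists of the points at which all essential loops have length at least $\varepsilon$. By Breslin's construction~\cite{Breslin}, $M$ has a geodesic triangulation $\mathcal T$ in which every tetrahedron meeting the thick part has diameter at most $\varepsilon/10$ and is bilipschitz to a standard simplex, with a universal constant. We call these tetrahedra \emph{thick}. By the \emph{tubes} we mean the components of the thin part, closed and slightly shrunken, so that their boundaries are transverse to $\mathcal T$ and their interiors contain all the other tetrahedra. A thick tetrahedron meets at most one tube, and it does so in a convex set.

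\section{Proof}\label{sec:proof}

Until the end of this section, $M$ is a closed hyperbolic $3$-manifold of rank $r$. We will show that a partial coloring with $W\neq M$ can be replaced by one with fewer seeds, at a cost of $O(r)$ in $g(W)$. We begin with two topological lemmas.

\begin{lemma}\label{lem:reduce}
Let $Q$ be a reduction of $P$ in $N$.
\begin{enumerate}
\item We have $g(Q)\le g(P)$, and the total genus of $\partial Q$ is at most that of $\partial P$. If $P$ and all the moves lie in the interior of a compact manifold $N'$, then $g(N'-Q)\le g(N'-P)$.
\item In $\pi_1N$, the group of each component of $Q$ is conjugate into the image of the group of a component of $P$.
\item Suppose the reduction avoids an essential $W\subset\inte P$. Then every map to $N$ from an expansion $V_P$ of $P$ factors through an expansion $V_Q$ of $Q$. If $\partial P$ contains no sphere, we may take $\chi(V_Q)\ge\chi(V_P)$.
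\end{enumerate}
\end{lemma}

\begin{proof}
A compression attaches a $2$-handle to one side of $\partial P$ and removes a $1$-handle from the other. A ball move discards components and attaches a $3$-handle. This gives (2) and, by (G1) and (G2), also (1).

For (3), keep the added graph when a move enlarges $P$. When a $1$-handle is removed, replace it by an edge. When components inside a ball are removed, replace them by vertices. Compressions do not decrease the Euler characteristic of the expansion.

If $\partial P$ contains no sphere, then a sphere can arise only by compressing a torus $T$. We treat that compression and the ensuing ball move as a single move. It adds or removes a region $R$ bounded by $T$, which is a solid torus or lies in a ball. If $R$ is added, the boundary loses some components, none of them spheres, so $\chi(P)=\frac12\chi(\partial P)$ does not decrease. If $R$ is removed, then each component of $P$ in $R$ has $\chi\le0$ and maps to $N$ through a circle, up to homotopy. We replace it by that circle.
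\end{proof}

\begin{lemma}\label{lem:tower}
Let $N$ be compact and aspherical, let $W\subset N$ be essential, and let $V$ be an expansion of $W$ with $\chi(V)\le0$. Let $K$ be obtained from $V$ by attaching a $2$-cell. Suppose $f\colon K\to N$ extends the inclusion of $W$ and has infinite image on $\pi_1$. Then $f$ factors through an expansion $V'$ of an essential submanifold $W'$, with $W\subset\inte W'$ and $\chi(V')\ge\chi(V)$.
\end{lemma}

\begin{proof}
Make $f$ simplicial. Let $N_0$ be a regular neighborhood of $f(K)$, enlarged by balls in $N$ until it is irreducible. The inclusion of $f(K)$ in $N_0$ is $\pi_1$-surjective. If $H_1(K;\mathbb Z_2)\to H_1(N_0;\mathbb Z_2)$ is not onto, lift $f$ to a connected double cover $\widehat N_0$ and construct $N_1\subset\widehat N_0$ in the same way. Each lift increases the number of simplices in the image of $K$. So we arrive at $N_t$ for which $H_1(K;\mathbb Z_2)$, and hence $H_1(V;\mathbb Z_2)$, maps onto $H_1(N_t;\mathbb Z_2)$. All these manifolds are aspherical and contain a copy of $W$ as an essential submanifold.

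We claim that $\chi(N_t)\ge\chi(V)$. Betti numbers are taken mod $2$. If $W=\emptyset$, then $\chi(N_t)\ge\min\{0,1-b_1(N_t)\}\ge\chi(V)$. Otherwise, let $X$ be a component of $N_t-W$ and put $A=X\cap W$. If $A\ne\partial X$, then $b_3(X,A)=0$. If $A=\partial X$, then $\chi(X,A)=-\frac12\chi(A)\ge0$. In both cases $\chi(X,A)\ge -b_1(X,A)$. Summing over $X$ gives
\[
\chi(N_t)\ge\chi(W)-b_1(N_t,W)\ge\chi(W)-b_1(V,W)=\chi(V).
\]

We now descend the tower, maintaining the following statement: the lift of $f$ factors through an expansion, of Euler characteristic at least $\chi(V)$, of a submanifold $X$ which contains $W$ in its interior and has no spherical boundary component. At the top we take $X=N_t$.

Suppose the statement holds in $\widehat N_i$, and let $\tau$ be the deck involution. By Lemma~\ref{lem:reduce} we may assume that $X$ is essential. Put $S=\partial X$. By an isotopy fixing $W$, arrange that all curves of $S\cap\tau(\partial W)$ are essential. Subject to this, make $S$ transverse to $\tau S$ with the fewest curves of intersection.

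Suppose one of these curves is inessential. Then there is a disk $D\subset\tau S$ with $D\cap S=\partial D$, and $\partial D$ bounds a disk $D'\subset S$. Both disks miss $W\cup\tau W$, because $\partial D$ does and because $S\cap\tau(\partial W)$ has no inessential curve. The sphere $D\cup D'$ bounds a unique ball. If $\tau(\partial D)=\partial D$, then $\tau D=D'$ and the ball is invariant, which is impossible as $\tau$ has no fixed point. Hence $D\cap\tau D=\emptyset$. Now push $D'$ across the ball to a disk parallel to $D$ and disjoint from $\tau S$. This removes $\partial D$ from $S\cap\tau S$ and creates no new curves, contrary to minimality.

Thus $S$ and $\tau S$ cut each other into pieces with $\chi\le0$. It follows that neither $X\cap\tau X$ nor $X\cup\tau X$ has a spherical boundary component. The image $X'$ of $X$ in $N_i$ is double covered by $X\cup\tau X$, so
\[
\chi(X')=\chi(X)-\tfrac12\chi(X\cap\tau X)\ge\chi(X).
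\]
Attaching the same graph to $X'$ gives the statement in $N_i$. A last reduction, in $N$, completes the proof.
\end{proof}

Next we construct the regions in which the seeds will be allowed to move.

\begin{definition}
A \emph{barrier} is a smooth submanifold $\Omega\subset M$ such that $\Per(\Omega)\le\Per(F)+\vol(F\setminus\Omega)$ for every measurable $F\supset\Omega$.
\end{definition}

By the first variation formula, the boundary of a barrier has mean curvature at least $-1$.

\begin{lemma}\label{lem:barrier}
\begin{enumerate}
\item Let $E\subset M$ be a neighborhood of a compact set $K$, with finite perimeter. There is a barrier $\Omega$ with $K\subset\inte\Omega$ and $\Per(\Omega)+\vol(\Omega)\le\Per(E)+\vol(E)$.
\item If $\Omega$ is a barrier and $x\notin\inte\Omega$, then every embedded ball $B(x,\rho)$ satisfies $\vol(B(x,\rho)\setminus\Omega)\ge c_0\rho^3$, where $c_0>0$ is universal.
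\item If the interior of a barrier contains the boundary of a tube, then it contains the tube.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a smooth submanifold $D$ with $K\subset\inte D$ and $D\subset\inte E$. Extend its outward unit normal to a vector field $\xi$ with $|\xi|\le1$. Choose a smooth function $h\ge0$, supported in $E$, with $h>1+\dv\xi$ on $D$. Let $\Omega$ minimize
\[
\mathcal J(F)=\Per(F)+\vol(F)-\int_Fh .
\]
A minimizer exists and has smooth boundary, by the regularity theory for prescribed mean curvature in dimension three~\cite{Maggi,FMorgan}. By the divergence theorem,
\[
\Per(\Omega\cup D)-\Per(\Omega)\le\Per(D)-\Per(\Omega\cap D)\le\int_{D\setminus\Omega}\dv\xi .
\]
So $\mathcal J(\Omega\cup D)<\mathcal J(\Omega)$ unless $D\subset\Omega$. Since $h\ge0$, the minimizer is a barrier. Since $\int_\Omega h\le\int_Eh$, the stated inequality follows from $\mathcal J(\Omega)\le\mathcal J(E)$.

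(2) Let $v(\rho)$ and $p(\rho)$ be the volume and perimeter of $B(x,\rho)\setminus\Omega$. Comparing $\Omega$ with $\Omega\cup B(x,\rho)$ gives $p\le2v'+v$ for almost all $\rho$. In $\mathbb H^3$ we have $p\ge2v$ and $p\ge v^{2/3}$. Hence $v^{2/3}\le4v'$, and we integrate.

(3) Let $F$ be the part of the tube outside the barrier. Filling it in shows that $\Per(F)\le\vol(F)$. The unit radial vector field of the tube has divergence at least $2$, so $\Per(F)\ge2\vol(F)$. Thus $F$ is empty.
\end{proof}

\begin{lemma}\label{lem:metric}
Let $\Omega\ne M$ be a component of a barrier, and let $K\subset\inte\Omega$ be compact. Then $\inte\Omega$ has a complete metric, with sectional curvature bounded below and at most $-1/4$, which is at least the hyperbolic metric everywhere and equals it near $K$. For this metric, $\inte\Omega$ deformation retracts to a compact submanifold with convex boundary. In particular, $\Omega$ is irreducible.
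\end{lemma}

\begin{proof}
Let $d$ be the distance to $\partial\Omega$. On a collar of $\partial\Omega$ missing $K$, the function $d$ is smooth, $\Delta d\le\sqrt2$, and $|\Hess d|\le\Lambda$ for some $\Lambda$. Let $\psi\colon[0,\infty)\to[0,1]$ satisfy $\psi(0)=0$ and $\psi=1$ on $[1,\infty)$, with $\psi'(t)$ proportional to $e^{-1/(1-t)}$ on $[0,1)$. Then $\psi''\le-\psi'$. For sufficiently small $\delta$, the function $\varphi(t)=\psi(t/\delta)$ satisfies
\[
\varphi''+\Lambda\varphi'\le0,\qquad \varphi^2+\varphi'^2\ge 9/10 .
\]

Multiply the hyperbolic metric by $\varphi(d)^{-2}$. The new sectional curvature of a plane $\Pi$ is
\[
-\varphi^2-\varphi'^2+\varphi\,\bigl(\varphi''s+\varphi'\tr_\Pi\Hess d\bigr),
\]
where $s$ is the squared length of the projection of $\nabla d$ to $\Pi$. This expression is bounded. Let $n$ be the unit normal of $\Pi$. Its component orthogonal to $\nabla d$ has squared length $s$, and $\Hess d$ annihilates $\nabla d$. Therefore $\tr_\Pi\Hess d=\Delta d-\Hess d(n,n)\le\sqrt2+\Lambda s$. The curvature is thus at most
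\[
-\varphi^2-\varphi'^2+\sqrt2\,\varphi\varphi'\le-\bigl(1-\tfrac1{\sqrt2}\bigr)(\varphi^2+\varphi'^2)<-\tfrac14 .
\]

The metric is complete because $\varphi$ is smooth and $\varphi(0)=0$. If the level set $\{d=t\}$ has hyperbolic principal curvatures $k_i$, its new ones are $\varphi k_i+\varphi'$, and these are positive for small $t$.
\end{proof}

A subset of a Riemannian manifold is \emph{totally convex} if it contains every geodesic segment whose endpoints it contains.

\begin{lemma}\label{lem:core}
Give $\inte\Omega$ the metric of Lemma~\ref{lem:metric}, and let $\widehat\Omega$ be the cover corresponding to a nontrivial finitely generated subgroup $H$. Then $\widehat\Omega$ has a smallest nonempty closed totally convex subset $C_0$, and this set is compact. For $t>0$, its closed $t$-neighborhood $C_t$ is a $C^1$ submanifold homotopy equivalent to $\widehat\Omega$, and
\[
\limsup_{t\to0}\ \area(\partial C_t)\le-16\pi\chi(H).
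\]
\end{lemma}

\begin{proof}
Every nonempty closed totally convex set contains all closed geodesics of $\widehat\Omega$, so the intersection $C_0$ of all such sets is nonempty. The manifold $\Omega$ is irreducible, has nonempty boundary, and has word-hyperbolic group. By Thurston's hyperbolization theorem, $\pi_1\Omega$ is a convex cocompact Kleinian group of infinite covolume. Its finitely generated subgroups are therefore quasiconvex~\cite[Proposition 7.1]{JMorgan}. In pinched negative curvature, the convex hull of a quasiconvex set lies within bounded distance of that set~\cite[Section 2.5]{Bowditch}. Hence $C_0$ is compact.

The set $C_t$ is totally convex, and $\Sigma_t=\partial C_t$ is a $C^{1,1}$ surface~\cite{Walter}. Its shape operator $S\ge0$ is defined almost everywhere. Since $\chi(\Sigma_t)=2\chi(H)$, the Gauss equation and the Gauss--Bonnet theorem give
\[
\tfrac14\area(\Sigma_t)\le-4\pi\chi(H)+\int_{\Sigma_t}\det S .
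\]
We show that the integral tends to zero.

For $y\in\Sigma_1$, let $\gamma\colon[0,1]\to\widehat\Omega$ be the shortest geodesic from $C_0$ to $y$. The map $y\mapsto\gamma(t)$ is a bilipschitz homeomorphism from $\Sigma_1$ to $\Sigma_t$. At almost every $y$, its derivative in a parallel frame is the solution $J(t)$ of the Jacobi equation $J''+RJ=0$ with $J(1)=I$ and $J'(1)=S(y)$. The shape operator at $\gamma(t)$ is $J'J^{-1}$. Thus
\[
\int_{\Sigma_t}\det S=\int_{\Sigma_1}\det J'(t).
\]
The last integrand is uniformly bounded, so it suffices to prove that $\det J'(0)=0$ at each such $y$.

Suppose that $J'(0)$ is invertible. Then $A=J(J')^{-1}$ is defined near $t=0$. It is symmetric, is positive definite for $t>0$, and satisfies $A'=I+ARA$. For small $t_0$, the solution $A_1$ of this equation with $A_1(t_0)=2A(t_0)$ exists on $[0,t_0]$. The difference $A_1-A$ satisfies a linear equation $X'=BX+XB^{\mathsf T}$, with $B=\frac12(A_1+A)R$, so it remains positive definite. Hence $A_1$ is positive definite on all of $[0,t_0]$.

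Let $\Sigma'$ be a small smooth surface tangent to $\Sigma_{t_0}$ at $\gamma(t_0)$, with half its shape operator there. Then $\Sigma'$ misses $\inte C_{t_0}$. Its inward parallel surfaces are smooth along $\gamma[0,t_0]$, with positive definite shape operators $A_1^{-1}$. Write them as the level sets of a function $u$ with $u(\gamma(t))=t$, and put $x=\gamma(0)$. We have $u\le0$ on $C_0$ near $x$, since a point with $u>0$ is at distance less than $t_0$ from $\Sigma'$.

The function $u+u^2$ has positive definite Hessian at $x$. So, for small $\eta$ and $\rho$, the function
\[
w=u+u^2-\eta\,d(x,\cdot)^2
\]
is convex on the closed ball $B_\rho$ of radius $\rho$ about $x$. It vanishes at $x$ and is at most $-\eta\rho^2$ on $C_0\cap\partial B_\rho$. Delete from $C_0$ the points of $B_\rho$ at which $w>-\eta\rho^2$. The remaining set is closed and nonempty. It is also totally convex: along a geodesic with endpoints in it, $w\le-\eta\rho^2$ at both ends of each passage through $B_\rho$, and hence throughout the passage. This contradicts the minimality of $C_0$.
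\end{proof}

We can now locate the moment at which a new relation appears.

\begin{lemma}\label{lem:relation}
Let $(W,V,f)$ be a partial coloring with $W\ne M$. After an isotopy of $W$ and a homotopy of $f$, there are barriers $\Omega$ and $\Omega'$, a compact $3$-manifold $C$, and an immersion $\pi\colon C\to M$ with image $U\subset\inte\Omega\cap\inte\Omega'$, such that the following hold.
\begin{enumerate}
\item The surface $\partial W$ lies within $\varepsilon/10$ of a closed minimal surface of area $O(r)$. Moreover,
\[
\area(\pi|_{\partial C})+\Per(\Omega')+\vol(\Omega'\setminus U)=O(r).
\]
\item We have $f(V)\subset\inte\Omega'$, and $f\colon V\to\Omega'$ is not $\pi_1$-injective.
\item Either $U=W$, or $U$ and $f(V)$ lie in a single component $N$ of $\inte\Omega\cap\inte\Omega'$. In the second case $f\colon V\to N$ is $\pi_1$-injective, and $\pi_*(\pi_1C)$ is conjugate to $f_*(\pi_1V)$ in $\pi_1N$.
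\end{enumerate}
\end{lemma}

\begin{proof}
Choose least area representatives for the components of $\partial W$, using the same one for parallel components. By~\cite{SY,FHS}, their images are embedded and disjoint, although some may be one-sided. So the inclusion of $W$ is isotopic to embeddings arbitrarily close to a map $j\colon W\to M$ whose restriction to $\partial W$ is a minimal immersion. This immersion has area at most $2\pi|\chi(\partial W)|=O(r)$. Each component of $W$ is either embedded by $j$ on its interior or collapsed onto the image of its boundary. We work with $j$ for now, and perturb it to an embedding at the end.

We construct compact sets $K_i$, barriers $\Omega_i$ containing $K_i$ in their interiors, and maps $f_i\colon V\to K_i$ which extend $j$ and are homotopic to $f$ in $M$. To begin, let $K_0=f_0(V)$, and apply Lemma~\ref{lem:barrier}(1) to a thin neighborhood of $K_0$. We obtain $\Omega_0$ with
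\[
\Per(\Omega_0)+\vol(\Omega_0\setminus j(W))=O(r).
\]
If $f_0\colon V\to\Omega_0$ is not $\pi_1$-injective, we are done, with $\Omega=\Omega'=\Omega_0$ and $C=U=W$.

The group $\pi_1V$ has cohomological dimension at most two, so its surjection onto $\pi_1M$ has a kernel. Fix a nontrivial element $\omega$ of this kernel.

Suppose that $f_i\colon V\to\Omega_i$ is $\pi_1$-injective. Then $\Omega_i\neq M$. Give the component containing $K_i$ a metric as in Lemma~\ref{lem:metric}, hyperbolic near $K_i$, and apply Lemma~\ref{lem:core} with $H=\pi_1V$. Lift $f_i$ to the corresponding cover. By the convex hull property, closed minimal surfaces in the cover lie in $C_0$. So the lift sends $\partial W$ into $C_0$. As the distance to $C_0$ is a convex function, it sends all of $W$ into $C_0$. Homotope the rest of $V$ into $C_0$, and let $f_{i+1}$ be the projection of the resulting map.

Let $\pi$ be the projection from the cover to $M$; it does not increase lengths. Choose $t>0$ so small that $\partial C_t$ and $\partial C_{2t}$ have area at most $16\pi r$, and $C_{2t}\setminus C_t$ has volume at most $1$. Put $U_i=\pi(C_t)$. The closed geodesic representing $\omega$ lies in $C_0$. Let $\gamma_i$ be its image in $M$, and let $\ell_i$ be the hyperbolic length of $\gamma_i$.

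Once $\ell_0$ is known, fix $\eta\in(0,\ell_0)$ so small that $\ell_0/\eta+1$ balls of radius $3\eta$ have total boundary area and total volume at most $1$. Let $K_{i+1}$ be the union of $U_i$ and the closed $\eta$-neighborhood of $\gamma_i$. We will see that $\ell_i\le\ell_0$, so $\pi(C_{2t})$ together with such a family of balls is a neighborhood of $K_{i+1}$. The topological boundary of $\pi(C_{2t})$ lies in $\pi(\partial C_{2t})$. Hence Lemma~\ref{lem:barrier}(1) provides $\Omega_{i+1}$ with
\[
\Per(\Omega_{i+1})+\vol(\Omega_{i+1}\setminus U_i)=O(r).
\]
This bound does not depend on $i$.

We claim that the process stops. Since $\omega$ is trivial in $M$, the loop $\gamma_i$ lifts to a loop in $\mathbb H^3$. Contract the lift toward one of its points by the factor $1-\eta/\ell_0$. No point moves farther than $\eta$, so the homotopy projects into $K_{i+1}$, where the next metric is hyperbolic. If $f_{i+1}\colon V\to\Omega_{i+1}$ is again $\pi_1$-injective, it follows that
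\[
\ell_{i+1}\le(1-\eta/\ell_0)\,\ell_i .
\]
But once $\ell_i<\eta$, the loop $\gamma_i$ is null-homotopic in $K_{i+1}$. So there is a first $i$ for which $f_{i+1}\colon V\to\Omega_{i+1}$ is not $\pi_1$-injective.

Take $\Omega=\Omega_i$, $\Omega'=\Omega_{i+1}$, $C=C_t$ and $f=f_{i+1}$. Then $f$ is the composition of $\pi$ with a homotopy equivalence $V\to C$, and it is $\pi_1$-injective as a map to $\Omega$. This gives (3). All conclusions survive a small perturbation of $j$ to an embedding.
\end{proof}

The volume of $\Omega'$ may be enormous. The next lemma shows that its topology outside $W$ is nonetheless controlled.

\begin{lemma}\label{lem:genus}
Let $(W,V,f)$ be a partial coloring with $W\ne M$. There is an essential submanifold $Z_0$ with $\partial W\subset\inte Z_0$ and $g(Z_0)=O(r)$, such that $f$ factors through a map from $V$ to an expansion of $Z_0\cup W$ which is not $\pi_1$-injective.
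\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem:relation}.

\emph{Step 1: sorting the tetrahedra.} Identify each thick tetrahedron $\Delta$ of $\mathcal T$ with the standard simplex. Choose its \emph{center} uniformly at random in the concentric simplex of half the size, and independently choose a random point on each face of $\mathcal T$. The \emph{spokes} of $\Delta$ are the four segments from its center to the points on its faces. Call $\Delta$ \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(a)] $\Delta$ meets $\partial W$;
\item[(b)] a spoke of $\Delta$ meets $\pi(\partial C)\cup\partial\Omega'$;
\item[(c)] the center of $\Delta$ lies in $\Omega'\setminus U$;
\item[(d)] the center of $\Delta$ lies in $U$, but $\Delta\not\subset\inte\Omega\cap\inte\Omega'$.
\end{enumerate}

Let $B_\Delta$ be the ball of radius $\varepsilon/3$ about a point of $\Delta$ in the thick part. These balls are embedded and have bounded overlap. By the monotonicity formula for minimal surfaces, (a) holds for $O(r)$ tetrahedra. The random line containing a spoke has bounded density with respect to the invariant measure on lines. So, by Crofton's formula, the probability of (b) is at most a constant times the area of $\pi(\partial C)\cup\partial\Omega'$ in $\Delta$. The probability of (c) is $O(\vol(\Delta\cap\Omega'\setminus U))$.

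If $\Delta\not\subset\inte\Omega\cap\inte\Omega'$, then Lemma~\ref{lem:barrier}(2) gives a universal lower bound on $\vol(B_\Delta\setminus U)$. The relative isoperimetric inequality then bounds $\vol(B_\Delta\cap U)$, and with it the probability of (d), by a constant times the area of $\pi(\partial C)$ in $B_\Delta$. Summing over $\Delta$, the expected number of bad tetrahedra is $O(r)$. Fix a choice with $O(r)$ bad tetrahedra.

Call a thick tetrahedron which is not bad \emph{full} if its center lies in $U$, and \emph{empty} otherwise. A full tetrahedron lies in $\inte\Omega\cap\inte\Omega'$, and its spokes lie in $U\setminus\pi(\partial C)$. The spokes of an empty tetrahedron miss $\Omega'$. In particular, a full and an empty tetrahedron never share a face.

Call a tube bad if it meets a bad tetrahedron. For any other tube, the tetrahedra meeting its boundary are all full or all empty, and we name the tube accordingly. By Lemma~\ref{lem:barrier}(3), full tubes lie in $\inte\Omega\cap\inte\Omega'$.

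Let $Y$ be a thin regular neighborhood of the union of the bad tetrahedra and bad tubes. It is built from $O(r)$ solid tori by adding $O(r)$ simplices. Each simplex meets the solid tori in a convex set, and so contributes a bounded number of handles. Hence
\[
g(Y)=O(r).
\]
No component of $\partial W$ lies in a tube, so (a) implies $\partial W\subset\inte Y$. Each component of $M-Y$ is covered by full tetrahedra and tubes, or by empty ones. Empty components lie outside $W$, since $W\subset\Omega'$. Let $P$ be the union of the full components outside $W$. If $U=W$, then $P=\emptyset$, and we put $Q=\emptyset$ and skip the next step.

\emph{Step 2: $P$ reduces to $I$-bundles.} The manifold $N$ of Lemma~\ref{lem:relation}(3) contains $P$ and $W$. It is aspherical, because a sphere in $N$ bounds a unique ball in $M$, and this ball lies in both barriers by Lemma~\ref{lem:metric}.

Let $P_1$ be a component of $P$. Within $N$, loops in $P_1$ can be pushed out of the full tubes and then into the connected graph $\Gamma$ formed by the spokes of the thick tetrahedra meeting $P_1$. Since $\Gamma\subset U\setminus\pi(\partial C)$ and $C$ is compact, $\pi^{-1}(\Gamma)\to\Gamma$ is a nonempty finite covering. Therefore the image of $\pi_1P_1$ in $\pi_1N$ has a subgroup of finite index which is conjugate into $f_*(\pi_1V)\cong\pi_1V$.

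Let $Q$ be a reduction of $P$ in $N$ which avoids $W$, and let $Q_1$ be a component of $Q$. By Lemma~\ref{lem:reduce}(2), a subgroup $G_1$ of finite index in $\pi_1Q_1$ is conjugate into $\pi_1V$. Since $G_1$ is one-ended, Kurosh's theorem conjugates it into the group of a component of $W$. But $W$ is disjoint from $Q$. So, in the Bass--Serre tree of $N$ split along $\partial Q$, the group $G_1$ fixes both the vertex of $Q_1$ and some other vertex. It therefore lies in the group of a component of $\partial Q_1$. By~\cite[Theorem 10.5]{Hempel}, $Q_1$ is an $I$-bundle over a closed surface. By Lemma~\ref{lem:reduce}(1) and (G1), $Q$ has at most $g(Y)$ components.

\emph{Step 3: the genus of $Y\cup P$.} Let $Y'$ be the union of $Y\cup P$ with a thin neighborhood, inside the empty components, of the empty tubes and the $1$-skeleton of $\mathcal T$. Thus $Y'$ is obtained from $Y\cup P$ by attaching $0$- and $1$-handles.

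Let $L$ be the subcomplex of $\mathcal T$ consisting of the $1$-skeleton and all tetrahedra other than the empty ones. Then $L$ contains $W\cup P$, and $Y'\cup W$ is a neighborhood of $L$. The complex dual to $L$ consists of the centers of the empty tetrahedra and the pairs of spokes joining them, and it misses $\Omega'$. So an ambient isotopy fixing $L$ carries $\Omega'$ into the interior of $Y'\cup W$. After this isotopy, the reduction of $P$ to $Q$ takes place in $\inte Y'$.

An $I$-bundle glued along its entire boundary contributes one $1$-handle, together with $2$- and $3$-handles. Lemma~\ref{lem:reduce}(1) therefore gives
\[
g(Y')\le g(Y'-Q)+g(Y)\le g(Y'-P)+g(Y).
\]
The handles which turn $Y\cup P$ into $Y'$ also turn $Y$ into $Y'-P$. A handle whose feet lie on one component in the second process has this property in the first as well. By (G2),
\[
g(Y')-g(Y\cup P)\ge g(Y'-P)-g(Y).
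\]
Combining the two inequalities, $g(Y\cup P)\le2g(Y)=O(r)$.

Finally, let $Z_0$ be a reduction of $Y\cup P$ in $M$ which avoids a product neighborhood of $\partial W$. Then $g(Z_0)=O(r)$. The moves made outside $W$ reduce $Y\cup P\cup W$ to $Z_0\cup W$. By Lemma~\ref{lem:relation}(2), the map $V\to Y'\cup W$ is not $\pi_1$-injective. Its target collapses to $Y\cup P\cup W$ with a graph attached. Add edges if necessary to make this complex connected, and apply Lemma~\ref{lem:reduce}(3).
\end{proof}

\begin{corollary}\label{cor:step}
Let $(W,V,f)$ be a partial coloring with $W\ne M$. There is a partial coloring $(W',V',f')$ with
\[
W\subset\inte W',\qquad \sigma(V')<\sigma(V),\qquad g(W'-W)=O(r).
\]
\end{corollary}

\begin{proof}
Let $Z_0$ be given by Lemma~\ref{lem:genus}, and put $Z=Z_0\cup W$. Thicken the expansion of $Z$ to an abstract compact aspherical manifold $N$, obtained from $Z$ by attaching $0$- and $1$-handles. Attach a $2$-cell to $V$ along an essential loop which dies in $N$, and apply Lemma~\ref{lem:tower}. We obtain an expansion $V''$ of an essential $W''\subset N$, with $\chi(V'')\ge\chi(V)\ge1-r$. An isotopy fixing $W$ moves $W''$ off the cocores of the $1$-handles and into $\inte Z$. Then $W''$ is essential in $M$, and $(W'',V'')$ carries a partial coloring through which $f$ factors.

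Let $H$ be the image of $\pi_1V$ in $\pi_1V''$. The epimorphism $\pi_1V\to H$ has a kernel, but it is injective on each non-cyclic factor. Each such factor thus maps into a conjugate of a Grushko factor of $H$. By Stallings' form of Grushko's theorem~\cite{Stallings,Scott}, $\pi_1V$ is a free product of subgroups, one mapping onto each Grushko factor of $H$. Hence $\sigma(H)\le\sigma(V)$. If equality held, each of these subgroups would be a single Grushko factor. As $H$ is torsion-free, the epimorphism would then be injective. Therefore $\sigma(H)<\sigma(V)$.

\emph{Case 1: $\sigma(V'')\le\sigma(H)$.} Take $(W',V')=(W'',V'')$.

\emph{Case 2: $\sigma(V'')>\sigma(H)$.} Each non-cyclic Grushko factor of $H$ lies in a conjugate of the group of a unique component of $W''$. Let $W'$ be the union of the components which occur in this way; it contains $W$. Replace each non-cyclic factor by the conjugate containing it. If a component occurs more than once, keep one conjugate and replace each of the others by a single conjugating element. Together with the cyclic factors, we have $\sigma(H)$ subgroups and elements which generate a group containing $H$. They define an expansion $V'$ of $W'$ with $\sigma(V')=\sigma(H)$, and a $\pi_1$-surjective map $V'\to M$. By~\eqref{eq:chi},
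\[
\chi(V')=\chi(W')+1-\sigma(H)\ge\chi(W'')+1-\sigma(V'')=\chi(V'')\ge1-r .
\]

In both cases, $W'-W$ is a union of components of $Z_0$ cut along $S=\partial W\cup\partial W'$. Since $|\chi(S)|\le4r$ and $g(Z_0)=O(r)$, Theorem~\ref{thm:cut} gives $g(W'-W)=O(r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $M$ be closed. A generating set of size $r$ defines a partial coloring in which $W$ is empty and $V$ is a wedge of $r$ circles. Each application of Corollary~\ref{cor:step} lowers $\sigma$. So we obtain essential submanifolds
\begin{equation}\label{eq:chain}
\emptyset=W_0\subset W_1\subset\dots\subset W_k=M,\qquad k<r,
\end{equation}
with $g(W_{i+1}-W_i)=O(r)$ for every $i$. Each $\partial W_i$ has fewer than $r$ components. By (G3), $g(W_{i+1})\le g(W_i)+O(r)$, and therefore $g(M)=O(r^2)$.

Now suppose that $M$ has $m\ge1$ cusps. Then $m\le b_1(M)\le r(M)$. By~\cite{MR,FP}, there are infinitely many closed hyperbolic Dehn fillings $M'$ in which a Heegaard surface of minimal genus is isotopic to a Heegaard surface of $M$. Moving all cusps to one side of that surface adds at most $m$ to its genus. Since $r(M')\le r(M)$, we conclude that $g(M)\le g(M')+m=O(r(M)^2)$.
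\end{proof}

\section{Consequences and questions}\label{sec:cons}

\subsection{Manifolds with few incompressible surfaces}
For a closed manifold $M$, let $h(M)$ be the maximal number of disjoint, pairwise non-parallel, two-sided incompressible surfaces in $M$.

\begin{corollary}\label{cor:haken}
Every closed orientable hyperbolic $3$-manifold satisfies
\[
g(M)=O\bigl(r(M)\,(h(M)+1)\bigr).
\]
In particular, the ratio of Heegaard genus to rank is universally bounded among closed non-Haken hyperbolic manifolds.
\end{corollary}

\begin{proof}
Cut $M$ along one surface from each parallelism class of components of the surfaces $\partial W_i$ in~\eqref{eq:chain}. There are at most $h(M)+1$ pieces. Each is homeomorphic to a component of some $W_{i+1}-W_i$, and so has genus $O(r(M))$. Regluing the pieces costs $O(r(M))$ for each surface, by (G3) applied to a product neighborhood of that surface.
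\end{proof}

\subsection{Links and epimorphisms}
Let $t(L)$ denote the tunnel number of a link $L\subset S^3$, and let $r(L)$ denote the rank of its group. The rank is at most the meridional rank, and it can be much smaller.

\begin{corollary}
Every hyperbolic link satisfies $t(L)=O(r(L)^2)$. If $L$ is a hyperbolic knot whose exterior contains no closed essential surface, then $t(L)=O(r(L))$.
\end{corollary}

\begin{proof}
The first statement is a case of Theorem~\ref{thm:main}. In the second, all but finitely many Dehn fillings are non-Haken~\cite{Hatcher}. So we may use Corollary~\ref{cor:haken} in the last paragraph of the proof of the theorem.
\end{proof}

Rank does not increase under quotients. Hence, if $M$ is hyperbolic of finite volume and $\pi_1M$ is a quotient of the group of a compact $3$-manifold $N$, then $g(M)=O(g(N)^2)$. This applies, for instance, whenever $N$ admits a degree-one map to $M$.

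We close with two things which the argument does not give. First, it does not decide whether $g(M)/r(M)$ is bounded in general. A stage in~\eqref{eq:chain} may use up a single seed while $\partial W$ has genus comparable to $r$, and we charge it for the whole surface. A linear bound would follow if each stage could be charged only for the decrease in $\sigma(V)$ and in $|\chi(V)|$. Second, the surfaces we construct need not be spheres, even when the seeds are meridians. Our bounds therefore concern the tunnel number of a link, and not its bridge number.

\end{document}
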